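\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\p}{\partial}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth isometric embedding of nonnegatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth Riemannian surface with curvature $K\ge0$ has a smooth
isometric embedding into Euclidean $3$-space near each of its points. Nothing
is assumed about the zeros of $K$. So the theorem of Janet and Cartan, which
is false for general smooth metrics, remains true under nonnegative curvature.
This answers the question left open in 1985 by Lin, whose embeddings have only
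finitely many derivatives. In a complete surface with $0\le K\le1$, the
construction immerses every geodesic disk of radius less than $\pi/2$.
\end{abstract}

\maketitle

\section{Introduction}
A Riemannian surface is \emph{realizable} at a point if some neighborhood of
that point has a smooth ($\C^\infty$) isometric embedding into $\R^3$. The
question of which surfaces have this property goes back to Schl\"afli, and
appears in the problem list of Yau \cite{yau}. Janet \cite{janet} and Cartan
\cite{cartan} proved that analytic metrics are always realizable, and the same
is classical for smooth metrics at points where the curvature $K$ is not zero
\cite{han-hong}. On the other hand, a recent preprint \cite{openai} gives a
smooth metric which fails to be realizable at a point. For $K\ge0$ the basic
result is due to Lin \cite{lin85}: for every finite $k$, some neighborhood of
the point has a $\C^k$ isometric embedding. These neighborhoods shrink as $k$
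grows, so they do not produce a smooth embedding. Hong and Zuily
\cite{hong-zuily87} obtained smooth solutions under further hypotheses on the
zeros of $K$, such as vanishing to finite order. To our knowledge the general
case has been open since then. We prove:

\begin{theorem}\label{thm:main}
A smooth Riemannian surface with $K\ge0$ is realizable at each of its points.
Moreover, each point has a neighborhood with uncountably many smooth isometric
embeddings into $\R^3$, no two of which differ by a rigid motion.
\end{theorem}

So a smooth metric can fail to be realizable only at a limit of points of
negative curvature. If self-intersections are allowed, the neighborhoods have
a definite size. By a \emph{geodesic disk} we mean an open metric ball whose
radius does not exceed the injectivity radius at its center.

\begin{theorem}\label{thm:disk}
In a complete smooth surface with $0\le K\le1$, every geodesic disk of radius
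less than $\pi/2$ has a smooth isometric immersion into $\R^3$.
\end{theorem}

Some restriction on the disk is needed, since there are positively curved
closed disks with no $\C^2$ isometric immersion into $\R^3$
\cite{gromov-rokhlin}. Both theorems are consequences of the next one, in
which $\det_g$ is the determinant in an orthonormal frame.

\begin{theorem}\label{thm:codazzi}
Let $g=B^2dx^2+dt^2$, $B>0$, be a smooth metric on an open set
$\Omega\subset\R^2$, and $f\ge0$ be a smooth function on $\Omega$. On every open
set $\Omega'$ with compact closure in $\Omega$ there is a smooth, nowhere zero,
positive semidefinite Codazzi tensor $\II$ with $\det_g\II=f$.
\end{theorem}

With $f=K-c$, this gives smooth local embeddings of surfaces with $K\ge c$ into
the $3$-dimensional space form of curvature $c$. With $B\equiv1$, it shows that
for every smooth $f\ge0$ on $\R^2$ the Monge--Amp\`ere equation $\det D^2u=f$
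has a smooth convex solution on any disk. We do not know whether
Theorem~\ref{thm:main} holds for $K\le0$.

The proof rests on locating the places where derivatives are lost. As in
\cite{lin85}, we look for a surface with one large principal curvature, of
order $\mu^{-1/2}$. Our unknown is a foliation by curves
$t\mapsto(x(\sigma,t),t)$, whose leaves become the rulings wherever the surface
is flat. When $B\equiv1$ the equation for the leaves is
$$
\p_t^2x+\mu\,\p_\sigma\big(f(x,t)\,\p_\sigma x\big)=0 .
$$
If $f=x^2$ and the line $x=0$ is a leaf, the linearization near this leaf is
modeled on $\p_t^2v+\mu\,\p_\sigma^2(\sigma^2v)=0$. The last equation has the
solution $\max(\sigma,0)^\lambda\cos t$, where $\mu(\lambda+1)(\lambda+2)=1$,
which has many derivatives when $\mu$ is small, but is not smooth. We show that
this is the only kind of obstruction: our solutions are smooth unless some leaf
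contains an arc along which $f$ vanishes to exactly second order. Such arcs may
be infinite in number, and their directions may be dense. But they pass through
a countable set of points, with a prescribed direction at each. So they are
avoided by all but countably many members of a family of foliations which turns
monotonically.

In Section~\ref{sec:reduction} we rewrite the Gauss--Codazzi equations as a
system for the foliation. In Section~\ref{sec:construction} we solve this
system with finitely many derivatives, for an interval of values of a turning
parameter $\theta$. In Section~\ref{sec:regularity} we show that the solution
is smooth for all but countably many $\theta$. The theorems are deduced in
Section~\ref{sec:proofs}. The arguments use only Fourier truncation and energy
estimates; in particular the Nash--Moser theorem is not needed.

This work was prompted by the examples of Ghomi, Qiu, Raffaelli, and Zhang
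\cite{gqrz}, which show that another theorem on analytic surfaces,
Alexandrov's rigidity of tight surfaces, breaks down in the smooth category.
There too the analysis is organized around special leaves of a foliation, the
closed asymptotic curves, although no result of that paper is used here. Our
coordinates are a version of the partial Legendre transform, which Guan
\cite{guan} and Sawyer--Wheeden \cite{sawyer-wheeden} applied to degenerate
Monge--Amp\`ere equations. They are also the Lagrangian coordinates for the
fluid interpretation of the Gauss--Codazzi equations \cite{csw}. The use of a
compactness inequality to obtain estimates of all orders goes back to Kohn and
Nirenberg \cite{kohn-nirenberg}. For $K<0$, a counterpart of
Theorem~\ref{thm:disk} is due to Poznyak \cite{poznyak}. See
\cite{lin86,han-hong-lin,han-hong} for other cases of the local problem, and
\cite{guan-li,hong-zuily95} for $\C^{1,1}$ embeddings of nonnegatively curved
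spheres.

\section{Reduction to a Foliation}\label{sec:reduction}

We first transfer the data of Theorem~\ref{thm:codazzi} to a cylinder
(Section~\ref{subsec:gc}). Then we write down a system of equations whose
solutions yield Codazzi tensors (Section~\ref{subsec:system}), and state the
existence result which occupies the next two sections.

\subsection{The Gauss--Codazzi equations}\label{subsec:gc}
For $\II=L\,dx^2+2M\,dx\,dt+N\,dt^2$, the Codazzi equations of
$g=B^2dx^2+dt^2$ are
\begin{equation}\label{eq:codazzi}
(L/B)_t-(M/B)_x=B_tN,\qquad\qquad (BN)_x-(BM)_t=B_xN,
\end{equation}
and the condition $\det_g\II=f$ reads
\begin{equation}\label{eq:gauss}
LN-M^2=\kappa,
\end{equation}
where $\kappa=fB^2$. Let $0\le\chi\le1$ be a smooth function with compact
support in $\Omega$ which equals $1$ on $\Omega'$. After a translation, its
support lies in a rectangle $(0,\ell)\times(0,T)$. Replace $\kappa$ by
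$\chi\kappa$ and $B$ by $\chi B+1-\chi$, and extend them periodically in $x$.
From now on, then, $B>0$ and $\kappa\ge0$ are arbitrary smooth functions on the
cylinder $S\times I$, where $S\coloneqq\R/\ell\mathbf Z$ and
$I\coloneqq[0,T]$. It suffices to solve \eqref{eq:codazzi} and \eqref{eq:gauss}
on this cylinder with $L>0$.

\subsection{The system}\label{subsec:system}
The unknowns are functions $x$, $q$, $n$ of $(\sigma,t)$ such that $x-\sigma$,
$q$, $n$ are defined on $S\times I$. We call the curves
$t\mapsto(x(\sigma,t),t)$ \emph{leaves}. Primes denote derivatives in $\sigma$,
and dots denote derivatives in $t$ with $\sigma$ fixed. The functions $B$,
$\kappa$ and their partial derivatives $B_x$, $B_t$, $\kappa_x,\dots$ are always
evaluated at $(x(\sigma,t),t)$. For a constant $\mu\ge0$ put
$$
a\coloneqq\frac{\mu\kappa}{n},\qquad c\coloneqq\frac1{nB^2},\qquad
Q\coloneqq c\,q^2+a\,(x')^2,
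$$
and consider the system
\begin{equation}\label{eq:system}
\dot x=c\,q,\qquad\quad
\dot q=\frac{B_x}{B}\,Q-(ax')',\qquad\quad
\dot n=\frac{B_t}{B}\,Q .
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $\mu>0$, and $(x,q,n)$ be a smooth solution of \eqref{eq:system} with
$x'>0$ and $n>0$. Then \eqref{eq:codazzi} and \eqref{eq:gauss} have a smooth
solution on $S\times I$ with $L>0$, such that $-M/L$ is the slope $\dot x$ of
the leaves.
\end{lemma}
\begin{proof}
The map $(\sigma,t)\mapsto(x,t)$ is a diffeomorphism of the cylinder. So we may
regard $p\coloneqq\dot x$ and $\rho\coloneqq n/(\sqrt\mu\,x')$ as functions of
$(x,t)$. Set
$$
L\coloneqq B\rho,\qquad M\coloneqq-B\rho p,\qquad
N\coloneqq B\rho p^2+\frac{\kappa}{B\rho}.
$$
Then \eqref{eq:gauss} holds, and \eqref{eq:codazzi} becomes
\begin{equation}\label{eq:euler}
\rho_t+(\rho p)_x=B_tN,\qquad
(B^2\rho p)_t+(B^2\rho p^2)_x+(\kappa/\rho)_x=B_xN .
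\end{equation}
For any function $F(x,t)$ we have $x'F_x=F'$ and
$x'\big(F_t+(Fp)_x\big)=(x'F)^{\displaystyle\cdot}$. Furthermore,
$$
\sqrt\mu\,x'\rho=n,\qquad \sqrt\mu\,x'B^2\rho p=q,\qquad
\sqrt\mu\,\kappa/\rho=ax',\qquad \sqrt\mu\,x'BN=Q .
$$
Hence multiplication by $\sqrt\mu\,x'$ turns \eqref{eq:euler} into the last two
equations of \eqref{eq:system}.
\end{proof}

We solve \eqref{eq:system} subject to the conditions
\begin{equation}\label{eq:bc}
x(\sigma,T)=\sigma,\qquad q(\sigma,0)=\theta,\qquad n(\sigma,0)=1,
\end{equation}
where $\theta$ is a constant. For $\mu=\theta=0$ a solution is
$(x,q,n)=(\sigma,0,1)$.

\begin{proposition}\label{prop:main}
There is $\epsilon>0$ such that, for each $\mu\in(0,\epsilon]$ and all but
countably many $\theta\in[0,\epsilon]$, the problem \eqref{eq:system},
\eqref{eq:bc} has a smooth solution with $x'>0$ and $n>0$. For fixed $\mu$, the
foliations given by different values of $\theta$ are everywhere transverse.
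\end{proposition}

\section{Construction of the Foliation}\label{sec:construction}

Here we solve \eqref{eq:system} with a limited number of derivatives. In
Section~\ref{subsec:truncation} we truncate the system to an ordinary
differential equation. Section~\ref{subsec:energy} gives an energy inequality,
which is applied to the derivatives of a solution in
Section~\ref{subsec:derivatives}, and to its variations in
Section~\ref{subsec:linear}. In Section~\ref{subsec:limit} we solve the
truncated problem and pass to the limit.

\subsection{The truncated problem}\label{subsec:truncation}
Let $|\cdot|_s$ be the norm of the Sobolev space $H^s(S)$, and $\|\cdot\|$ be
that of $L^2(S\times I)$. Let $P=P_k$ be the orthogonal projection of $L^2(S)$
onto the space $\T_k$ of real trigonometric polynomials of degree at most $k$.
It commutes with $\p_\sigma$, and does not increase any of the norms
$|\cdot|_s$. The \emph{truncated problem} is obtained by applying $P$ to the
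right sides of \eqref{eq:system}, and seeking a solution
$$
u\coloneqq(x-\sigma,\;q,\;n-1)\colon I\to\T_k^3
$$
which satisfies \eqref{eq:bc}. Fix $\delta\in(0,1)$ so small that
$|u|_6\le\delta$ implies $1/2\le x',n\le2$. We say that a solution of the
truncated problem is \emph{admissible} if $|u(t)|_6\le\delta$ for all $t\in I$.
Then the $\sigma$-derivatives of $u$ of order at most $5$ are uniformly bounded,
and $c$ lies between two positive constants.

Throughout, $\mu,\theta\in[0,\epsilon]$, where $\epsilon\le1$ will be decreased
finitely many times. The letter $C$, and the constants implicit in $O(\cdot)$,
depend only on $B$, $\kappa$, $\ell$, and $T$. Constants which may also depend
on an order of differentiation $s$ are denoted by $C_s$. None of them depends
on $k$, $\mu$, $\theta$, or $\epsilon$. Note that $0\le a\le C\epsilon$.

\begin{lemma}\label{lem:low}
Every admissible solution satisfies $\sup_I|u|_4\le C\epsilon$.
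\end{lemma}
\begin{proof}
Since $H^s(S)$ is an algebra for $s\ge1$, and is preserved by composition with
smooth functions, the equations give
$|\dot q|_4+|\dot n|_4\le C(|q|_4+\mu)$ and $|\dot x|_4\le C|q|_4$. Gronwall's
inequality bounds $q$. Then $n-1$ and $x-\sigma$ are bounded by integrating from
$t=0$ and $t=T$ respectively.
\end{proof}

\subsection{The energy inequality}\label{subsec:energy}
Fix an admissible solution. For functions $v$, $w$, $z$ on $S\times I$ put
$$
E(v,w,z)\coloneqq\|\dot v\|^2+\|w\|^2+\|\sqrt a\,v'\|^2
+\sup_I\big(|v|_0^2+|z|_0^2\big).
$$

\begin{lemma}\label{lem:energy}
Suppose that $v,w,z\colon I\to\T_k$ satisfy $v(T)=w(0)=z(0)=0$ and
\begin{equation}\label{eq:model}
\dot v=P(cw+f_1),\qquad
\dot w=P\big(-(av'+ah)'+bv'+f_2\big),\qquad
\dot z=Pf_3,
\end{equation}
for some smooth functions $b$, $h$, $f_1$, $f_2$, $f_3$. Then
$$
E(v,w,z)\le C\Big(\|f_1\|^2+\|f_3\|^2+\|\sqrt a\,h\|^2
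+\iint\big(|f_2|+|b'v|\big)|v|\Big).
$$
\end{lemma}
\begin{proof}
The boundary conditions give $\iint(\dot vw+v\dot w)=0$. Since $v$ and $w$ take
values in $\T_k$, we may drop $P$ in this integral. Integration by parts in
$\sigma$ then yields
$$
\iint\big(cw^2+a(v')^2\big)=\iint\big(-f_1w-ahv'+\tfrac12b'v^2-f_2v\big).
$$
By the Cauchy--Schwarz inequality, this bounds $\|w\|^2+\|\sqrt a\,v'\|^2$ as
claimed. Finally $\|\dot v\|\le C(\|w\|+\|f_1\|)$,
$\sup_I|v|_0\le C\|\dot v\|$, and $\sup_I|z|_0\le C\|f_3\|$.
\end{proof}

\subsection{The derivatives of a solution}\label{subsec:derivatives}
Write $x^{(s)}$ for $\p_\sigma^sx$, and set
$$
E_s\coloneqq E\big(x^{(s)},q^{(s)},n^{(s)}\big),\qquad\qquad
m\coloneqq\kappa+|\kappa_x|+|\kappa_{xx}| .
$$
The next lemma is the main estimate. Its point is that $\epsilon$ does not
depend on $s$, and that the only term of top order on the right side carries
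the weight $m$.

\begin{lemma}\label{lem:high}
If $\epsilon$ is small enough, then every admissible solution satisfies, for
all $s\ge5$,
$$
E_s\le C_s\Big(\mu^2\|m\,x^{(s)}\|^2+\epsilon^2+\sum_{5\le j<s}E_j\Big).
$$
\end{lemma}
\begin{proof}
Put $(v,w,z)\coloneqq(x^{(s)},q^{(s)},n^{(s)})$. These functions satisfy the
boundary conditions of Lemma~\ref{lem:energy}. Differentiate the right sides of
\eqref{eq:system} $s$ times in $\sigma$. The result is a sum of monomials, each
of which is a smooth function of $(x,t,n)$ times a product of factors
$x^{(j)}$, $n^{(j)}$ with $j\ge1$ and $q^{(j)}$ with $j\ge0$. The orders $j$ in a
monomial add up to at most $s+2$, and each monomial contains $\mu$ or some
$q^{(j)}$. Call a monomial \emph{leading} if it has a factor of order at least
$s$. Then its other factors have order at most $2$, and so are bounded.

Let $R$ stand for any of the sums of nonleading monomials. We claim that
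$|R|_0\le C_s(\epsilon+|u|_{s-1})$ for each $t$. If all factors of a nonleading
monomial have order at most $3$, it is bounded by $C_s\epsilon$, by
Lemma~\ref{lem:low}. Otherwise, write its factors of order $j>3$ as derivatives
of order $j-3$ of the bounded function $u'''$. These new orders add up to at
most $s-4$: a single such factor has $j\le s-1$, while two or more have total
order at most $s+2$. By the Gagliardo--Nirenberg--Moser inequality
\cite[Ch.~13, \S3]{taylor}, a product of derivatives of a bounded function $F$,
whose orders add up to $J$, has $L^2$ norm at most a constant times $|F|_J$,
where the constant depends only on $J$ and $\sup|F|$. This proves the claim.
With Lemma~\ref{lem:low} we obtain
\begin{equation}\label{eq:R}
\|R\|^2\le C_s\Big(\epsilon^2+\sum_{5\le j<s}E_j\Big).
\end{equation}

Next we list the leading monomials. Apart from $(ax')'$, the right sides of
\eqref{eq:system} consist of the terms $cq$, $\phi q^2$, and
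$\mu\phi\kappa(x')^2$, where $\phi$ denotes smooth functions of $(x,t,n)$. We
have
\begin{align*}
(cq)^{(s)}&=cw+q(c_xv+c_nz)+R,\\
(\phi q^2)^{(s)}&=2\phi qw+q^2(\phi_xv+\phi_nz)+R,\\
\big(\mu\phi\kappa(x')^2\big)^{(s)}&=2\mu\phi\kappa x'v'+\mu\phi_n\kappa(x')^2z
+\mu\big((\phi\kappa)_x(x')^2+2s(\phi\kappa x')'\big)v+R .
\end{align*}
Here $q=O(\epsilon)$ by Lemma~\ref{lem:low}, and
$|\mu\kappa v'|\le C\sqrt\epsilon\sqrt a\,|v'|$. The only coefficient which
depends on $s$ is that of $v$ in the last line, and it is bounded by
$C_s\mu m$. For the remaining term, Leibniz's rule gives
$$
(ax')^{(s+1)}=av''+\Big((s+1)a'+\frac{\mu\kappa_xx'}{n}\Big)v'-\frac{ax'}{n}z'
+\alpha v+\beta z+R .
$$
The coefficients $\alpha$ and $\beta$ are combinations of $a''$,
$(\mu\kappa_x/n)'x'$, $(a/n)'x'$, $\mu\kappa_xx''/n$, and $ax''/n$. At most two
derivatives fall on $\kappa$ in these expressions, so
$|\alpha|+|\beta|\le C_s\mu m$. Set
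$$
h\coloneqq-\frac{x'z}{n},\qquad\qquad b\coloneqq-sa'-\frac{\mu\kappa_xx'}{n}.
$$
Then $|b'|\le C_s\mu m$ as well, and
$$
-(ax')^{(s+1)}=-(av'+ah)'+bv'-\alpha v-\big(\beta+(ax'/n)'\big)z+R,
$$
where $|(ax'/n)'|\le C\mu m$.

So $(v,w,z)$ satisfies a system of the form \eqref{eq:model}. With
$\Lambda\coloneqq|v|+|w|+|z|+\sqrt a\,|v'|$, we have shown that
\begin{align*}
|f_1|+\sqrt a\,|h|&\le C\sqrt\epsilon\,\Lambda+|R|,\\
|f_2|+|b'v|&\le C\sqrt\epsilon\,\Lambda+C_s\mu m\big(|v|+|z|\big)+|R|,\\
|f_3|&\le C\sqrt\epsilon\,\Lambda+C_s\mu m|v|+|R| .
\end{align*}
Since $\|\Lambda\|^2\le CE_s$ and
$\iint m(|v|+|z|)|v|\le\|\Lambda\|\,\|mv\|$, Lemma~\ref{lem:energy} yields
$$
E_s\le C\sqrt\epsilon\,E_s+C_s\big(\mu\|mv\|+\|R\|\big)E_s^{1/2}
+C_s\big(\mu\|mv\|+\|R\|\big)^2 .
$$
The first constant does not depend on $s$. Choosing $\epsilon$ with
$C\sqrt\epsilon\le1/2$, we get $E_s\le C_s(\mu\|mv\|+\|R\|)^2$, and
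\eqref{eq:R} completes the proof.
\end{proof}

\begin{lemma}\label{lem:apriori}
If $\epsilon$ is small enough, then every admissible solution satisfies
$E_s\le C\epsilon^2$ for $5\le s\le8$, and
$\sup_I|u|_6\le C\epsilon\le\delta/2$.
\end{lemma}
\begin{proof}
Since $m\le C$, we have $\|mx^{(s)}\|^2\le CE_s$. For the four values
$s=5,\dots,8$ and small $\epsilon$, the corresponding term in
Lemma~\ref{lem:high} may therefore be absorbed into the left side. This gives
$E_s\le C\epsilon^2$ successively. With Lemma~\ref{lem:low}, it follows that
$|x-\sigma|_8+|n-1|_8\le C\epsilon$ on $I$. Hence
$|\dot q|_6\le C(|q|_6+\mu)$, and Gronwall's inequality yields
$|q|_6\le C\epsilon$.
\end{proof}

\subsection{The variations of a solution}\label{subsec:linear}
The following lemma will be used twice: to apply the implicit function theorem,
and to show that the foliation turns monotonically with $\theta$.

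\begin{lemma}\label{lem:linear}
Let $(v,w,z)\colon I\to\T_k^3$ solve the linearization of the truncated
equations at an admissible solution, with $v(T)=z(0)=0$, and $w(0)$ equal to a
constant $\lambda$. If $\epsilon$ is small enough, then on $S\times I$
$$
|v|+|z|\le C|\lambda|,\qquad\qquad |w-\lambda|\le C\epsilon|\lambda| .
$$
\end{lemma}
\begin{proof}
The linearized equations have the form
\begin{align*}
\dot v&=P(cw+ev+ez),\\
\dot w&=P\big(-(av'+ah_0z+dv)'+ah_1v'+ev+ew+ez\big),\\
\dot z&=P(ah_2v'+ev+ew+ez),
\end{align*}
where $h_0=-x'/n$, $h_1=2x'B_x/B$, $h_2=2x'B_t/B$, $d=\mu\kappa_xx'/n$, and $e$
stands for various coefficients, each term of which contains $q$ or $\mu$. By
Lemma~\ref{lem:apriori}, the $\sigma$-derivatives of $a$, $d$, $e$ of orders
$0,\dots,4$ are $O(\epsilon)$, while those of $c$ and $h_i$ are bounded.

For $0\le s\le3$ let
$(v_s,w_s,z_s)\coloneqq\p_\sigma^s(v,w-\lambda,z)$, and put
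$$
\Lambda_s\coloneqq|v_s|+|w_s|+|z_s|+\sqrt a\,|v_s'|,\qquad\qquad
F_s\coloneqq E(v_s,w_s,z_s).
$$
Differentiating $s$ times shows that $(v_s,w_s,z_s)$ satisfies the hypotheses of
Lemma~\ref{lem:energy} with $h=h_0z_s$, $b=-sa'-d$, and
$$
|f_1|+|f_2|+|f_3|+\sqrt a\,|h|+|b'v_s|
\le C\sqrt\epsilon\,\Lambda_s+C\sum_{j<s}\Lambda_j+C|\lambda| .
$$
For small $\epsilon$ that lemma gives $F_s\le C(\lambda^2+\sum_{j<s}F_j)$. So
$F_s\le C\lambda^2$ for $s\le3$. In particular $|v|_3+|z|_3\le C|\lambda|$ on
$I$, and $\int_I|w|_1\,dt\le C|\lambda|$. The second linearized equation gives
$|\dot w|_1\le C\epsilon(|v|_3+|z|_2+|w|_1)$. Integrating in $t$, we obtain
$|w-\lambda|_1\le C\epsilon|\lambda|$. The lemma follows, since $|\cdot|_1$
controls the supremum norm.
\end{proof}

\subsection{The limit}\label{subsec:limit}
We now produce admissible solutions, and let $k\to\infty$.

\begin{lemma}\label{lem:exist}
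For each $k$ there is a family of admissible solutions $u_k$ of the truncated
problem, which depends smoothly on $(\mu,\theta)\in[0,\epsilon]^2$.
\end{lemma}
\begin{proof}
The truncated equations form a smooth ordinary differential equation in a
neighborhood of the compact set $\{|u|_6\le\delta\}\subset\T_k^3$. Let $\mathcal S$
be the set of all $(\mu,\theta,\xi)\in[0,\epsilon]^2\times\T_k$ such that the
solution with $u(0)=(\xi,\theta,0)$ exists on $I$, satisfies $|u|_6\le\delta$,
and has $x(\sigma,T)=\sigma$. Then $\mathcal S$ is compact, and contains
$(0,0,0)$. At each point of $\mathcal S$, the solution satisfies
$|u|_6\le\delta/2$ by Lemma~\ref{lem:apriori}. There the map
$\xi\mapsto x(\cdot,T)-\sigma$ from $\T_k$ to itself has injective differential,
by Lemma~\ref{lem:linear} with $\lambda=0$. So, by the implicit function
theorem, the projection $\mathcal S\to[0,\epsilon]^2$ is a local homeomorphism
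with smooth local inverses. Since $\mathcal S$ is compact and nonempty, this
projection is a covering map. As the square is simply connected, it has a
section.
\end{proof}

Fix $\mu\in(0,\epsilon]$. The functions $u_k$ are uniformly Lipschitz in
$\sigma$ by admissibility, in $t$ by the equations, and in $\theta$ by
Lemma~\ref{lem:linear} with $\lambda=1$. After passing to a subsequence, they
converge uniformly in $(\sigma,t,\theta)$. Denote the limit by
$u^\theta=(x^\theta-\sigma,q^\theta,n^\theta-1)$. Since $|u_k|_6\le\delta$,
interpolation shows that the convergence holds in $\C(I;H^5)$ for each $\theta$.
So $u^\theta$ is $\C^1$ in $(\sigma,t)$, solves \eqref{eq:system} and
\eqref{eq:bc}, and has $(x^\theta)'\ge1/2$, $n^\theta\ge1/2$.

\begin{lemma}\label{lem:transverse}
If $\epsilon$ is small enough and $\theta_1\ne\theta_2$, then the foliations
given by $u^{\theta_1}$ and $u^{\theta_2}$ are everywhere transverse.
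\end{lemma}
\begin{proof}
Put $r\coloneqq q/n$. By Lemmas~\ref{lem:low} and \ref{lem:linear}, the
solutions $u_k$ satisfy
$$
x'\ge\tfrac12,\qquad|\p_\theta x|\le C,\qquad|r'|\le C\epsilon,\qquad
|\p_\theta r-1|\le C\epsilon .
$$
The corresponding inequalities for difference quotients pass to the limit. So if
$x^{\theta_1}(\sigma_1,t)=x^{\theta_2}(\sigma_2,t)$, then
$|\sigma_1-\sigma_2|\le C|\theta_1-\theta_2|$, and consequently
$$
\big|r^{\theta_1}(\sigma_1,t)-r^{\theta_2}(\sigma_2,t)\big|
\ge(1-C\epsilon)|\theta_1-\theta_2|>0 .
$$
Since $\dot x=r/B^2$, the two leaves have different slopes at their common point.
\end{proof}

The value of $\epsilon$ is now fixed for the rest of the paper.

\section{Regularity of the Foliation}\label{sec:regularity}

It remains to absorb the term $\|mx^{(s)}\|^2$ of Lemma~\ref{lem:high} for large
$s$, when the smallness of $\mu$ no longer helps. In
Section~\ref{subsec:resonance} we single out the values of $\theta$ for which
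this may fail, and show that they are countable. For the other values we prove a
compactness inequality in Section~\ref{subsec:compactness}, which is applied in
Section~\ref{subsec:smooth}.

\subsection{Resonant leaves}\label{subsec:resonance}
Let $Z\subset S\times I$ be the set of points $(x,t)$ where $\kappa=0$ and
$\kappa_{xx}>0$. Since $\kappa\ge0$, at every zero of $\kappa$ we have
$\kappa_x=0$ and $\kappa_{xx}\ge0$. So $Z$ is also the set where $\kappa=0$ and
$m>0$. We say that $\theta$ is \emph{resonant} if some leaf of $u^\theta$ lies
in $Z$ for all $t$ in an interval of positive length.

\begin{lemma}\label{lem:countable}
At most countably many $\theta\in[0,\epsilon]$ are resonant.
\end{lemma}
\begin{proof}
For each $t$, the points of $Z$ at height $t$ are nondegenerate zeros of
$\kappa_x(\cdot,t)$, and so are isolated. Hence the set $Z_0$ of points of $Z$
at rational heights is countable. Suppose that a leaf of $u^\theta$ lies in $Z$
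over an interval. Then $\kappa_x$ vanishes along this arc, and differentiation
gives $\dot x=-\kappa_{xt}/\kappa_{xx}$ there. So the foliation has slope
$-\kappa_{xt}/\kappa_{xx}$ at some point of $Z_0$. By
Lemma~\ref{lem:transverse}, each point of $Z_0$ accounts for at most one value
of $\theta$.
\end{proof}

\subsection{The compactness inequality}\label{subsec:compactness}
Fix a value of $\theta$ which is not resonant. Let $a_k$, $m_k$ be the functions
$a$, $m$ of $(\sigma,t)$ associated with $u_k$, and $a_\infty$, $m_\infty$ be
their uniform limits, which are associated with $u^\theta$.

\begin{lemma}\label{lem:compact}
For every $\eta>0$ there are constants $A$ and $k_0$ such that, for all
$k\ge k_0$ and all smooth functions $v$ on $S\times I$,
$$
\|m_kv\|^2\le\eta\big(\|v\|^2+\|\dot v\|^2\big)+A\,\|\sqrt{a_k}\,v\|^2 .
$$
\end{lemma}
\begin{proof}
Let $D$ be the compact set where $m_\infty^2\ge\eta/2$. For large $k$ we have
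$m_k^2\le\eta$ outside $D$, so it suffices to estimate the integral over $D$.
Let $\tau>0$ be small, and $J_t\coloneqq I\cap[t-\tau,t+\tau]$. If
$(\sigma,t)\in D$, then $a_\infty(\sigma,\cdot)$ does not vanish identically on
$J_t$. Indeed, otherwise $\kappa=0$ and $m>0$ along an arc of the leaf $\sigma$
near height $t$, and $\theta$ would be resonant. By continuity and compactness,
there is $\gamma>0$ such that
$$
\int_{J_t}a_k(\sigma,\cdot)\ge\gamma
$$
for all $(\sigma,t)\in D$ and all large $k$. For $\tilde t\in J_t$ we have
$v(\sigma,t)^2\le2v(\sigma,\tilde t)^2+2\tau\int_I\dot v(\sigma,\cdot)^2$.
Averaging over $\tilde t\in J_t$ with the weight $a_k(\sigma,\tilde t)$ gives
$$
v(\sigma,t)^2\le\frac2\gamma\int_I(a_kv^2)(\sigma,\cdot)
+2\tau\int_I\dot v(\sigma,\cdot)^2 .
$$
Multiply this by $m_k^2\le C$, and integrate over $D$. The lemma follows if
$\tau$ is chosen so that $2CT\tau\le\eta$.
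\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{subsec:smooth}
By Lemmas~\ref{lem:transverse} and \ref{lem:countable}, it suffices to show that
$u^\theta$ is smooth when $\theta$ is not resonant. We claim that, for each
$s\ge5$, the energies $E_s$ of the solutions $u_k$ stay bounded as
$k\to\infty$. For $s\le8$ this is Lemma~\ref{lem:apriori}. Let $s>8$, and assume
the claim for lower orders. Put $v\coloneqq x^{(s)}$, and drop the index $k$.
Integration by parts in $\sigma$ gives
$$
\|\sqrt a\,v\|^2=-\iint(av'+a'v)\,x^{(s-1)}\le C\,E_s^{1/2}E_{s-1}^{1/2}.
$$
So Lemmas~\ref{lem:high} and \ref{lem:compact} yield, for all large $k$,
$$
E_s\le C_s\Big(\eta E_s+A\,E_s^{1/2}E_{s-1}^{1/2}+1+\sum_{5\le j<s}E_j\Big).
$$
Here $C_s$ does not depend on $\eta$. Choosing $\eta$ with $C_s\eta\le1/2$
proves the claim.

It follows that $x^\theta-\sigma$ and $n^\theta$ belong to $L^\infty(I;H^s)$,
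and $q^\theta$ belongs to $L^2(I;H^s)$, for every $s$. Then the right sides of
\eqref{eq:system} belong to $L^1(I;H^s)$ for every $s$, and so
$u^\theta\in\C(I;H^s)$. Using \eqref{eq:system} repeatedly, we conclude that
$u^\theta\in\C^j(I;H^s)$ for all $j$ and $s$. Thus $u^\theta$ is smooth.\qed

\section{Proofs of the Theorems}\label{sec:proofs}

We use Bonnet's theorem: on a simply connected Riemannian surface, a smooth
Codazzi tensor $\II$ with $\det_g\II=K$ is the second fundamental form of a
smooth isometric immersion into $\R^3$.

\subsection{Proof of Theorem~\ref{thm:codazzi}}
Pass to the cylinder as in Section~\ref{subsec:gc}, and fix
$\mu\in(0,\epsilon]$. For all but countably many $\theta\in[0,\epsilon]$,
Proposition~\ref{prop:main} and Lemma~\ref{lem:reduction} give a smooth solution
$\II^\theta$ of \eqref{eq:codazzi} and \eqref{eq:gauss} with $L>0$. Since
$LN-M^2\ge0$, this tensor is positive semidefinite, and it does not vanish
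anywhere. Its restriction to $\Omega'$, where $B$ and $\kappa$ were not
modified, is the desired tensor.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
In geodesic parallel coordinates centered at the given point, the metric has the
form $B^2dx^2+dt^2$. Let $\Omega'$ be a small coordinate disk about this point,
and take $f=K$. By Bonnet's theorem, each of the uncountably many tensors
$\II^\theta$ above is the second fundamental form of a smooth isometric
immersion $X^\theta\colon\Omega'\to\R^3$. Each $X^\theta$ is an embedding on the
coordinate disk of radius $1/j$ for some integer $j$, and uncountably many
$\theta$ share the same $j$. By Proposition~\ref{prop:main}, the ratio $M/L$ at
the center takes different values for different $\theta$. A rigid motion changes
the second fundamental form at most by a sign. So no two of these embeddings
differ by a rigid motion.\qed

\subsection{Proof of Theorem~\ref{thm:disk}}
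Let $o$ be the center of the disk, and $r<\pi/2$ be its radius. Let $\gamma$ be
a complete unit speed geodesic with $\gamma(0)=o$, and $\nu$ be a parallel unit
normal field along it. Set
$$
\Phi(x,t)\coloneqq\exp_{\gamma(x)}\big(t\nu(x)\big),\qquad\qquad
(x,t)\in\Omega\coloneqq\R\times(-\pi/2,\pi/2).
$$
The pullback of the metric is $g=B^2dx^2+dt^2$, where $B_{tt}=-KB$, $B(x,0)=1$,
and $B_t(x,0)=0$. Since $K\le1$, Sturm's comparison theorem gives
$B\ge\cos t>0$. So $\Phi$ is a local isometry on $(\Omega,g)$, and every curve in
$\Omega$ of length at most $r$ which starts at the origin stays in the compact
rectangle $|t|\le r$, $|x|\le r/\cos r$. In particular, the exponential map
$\exp_0$ of $\Omega$ at the origin is defined on the disk of radius $r$, and
takes values in this rectangle. Hence
$$
\Psi\coloneqq\exp_0\circ\,(d\Phi_0)^{-1}\circ\exp_o^{-1}
$$
is a smooth map from the geodesic disk into the rectangle. As $\Phi\circ\Psi$ is
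the identity, $\Psi$ is a local isometry. Let $\Omega'$ be a slightly larger
open rectangle with compact closure in $\Omega$. Theorem~\ref{thm:codazzi} with
$f=K\circ\Phi$, together with Bonnet's theorem, gives a smooth isometric
immersion $X\colon\Omega'\to\R^3$. Then $X\circ\Psi$ is the desired immersion of
the disk.\qed

\end{document}
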